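\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\xx}{\mathtt x}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\title[Uniqueness of four end solutions]{Four end solutions of the Allen-Cahn equation are determined by their angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A four end solution of the Allen-Cahn equation $\Delta u=F'(u)$ in the plane is an entire solution which approaches the heteroclinic profile along four half lines. Kowalczyk, Liu and Pacard showed that these solutions form a connected family, and that the angle between the ends determines the solution if the ends are almost parallel. They conjectured that the angle is a global coordinate on the family. We prove this conjecture for the standard quartic potential: for every angle there is exactly one four end solution, up to rigid motions and sign, and its only bounded Jacobi fields come from translations. For a general even double well potential we show that the value of the solution at its center is a global coordinate. The main tool is a correspondence between solutions and spacelike graphs over a rhombus in Minkowski space.
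\end{abstract}

\maketitle

\section{Introduction}
\subsection{Four end solutions and their angle}

We study the uniqueness of four end solutions of
\begin{equation}\label{AC}
\Delta u=F'(u)\quad\text{in }\R^2 .
\end{equation}
Here $F\ge 0$ is smooth and even, it vanishes exactly at $\pm1$, $F'\neq0$ in $(0,1)$, and $F''(0)$, $F''(1)$ are nonzero. The standard example is
\begin{equation}\label{quartic}
F(u)=\tfrac12(1-u^2)^2 ,
\end{equation}
for which a dilation turns \eqref{AC} into $\Delta u=u^3-u$.

Let $H$ be the odd solution of $H''=F'(H)$ with $H(\pm\infty)=\pm1$. Take four half lines with distinct directions, and glue copies of $\pm H$ placed along them by a partition of unity. A solution is said to have \emph{four ends} if it differs from such a model by an element of $W^{2,2}(\R^2)$. Convergence of four end solutions means convergence of the lines, together with $W^{2,2}$ convergence of the remainders \cite{dKP}. By a theorem of Gui \cite{Gui}, after a rigid motion and a change of sign every four end solution satisfies
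\begin{equation}\label{even}
u(x,y)=u(-x,y)=u(x,-y),\qquad u_x>0\ \text{ for }x>0,\qquad u_y<0\ \text{ for }y>0 .
\end{equation}
We write $\M$ for the space of four end solutions satisfying \eqref{even}. The \emph{angle map} $\theta\colon\M\to(0,\frac\pi2)$ assigns to $u$ the angle between the $x$ axis and the end which lies in the first quadrant.

The saddle solution \cite{DFP} has $\theta=\frac\pi4$, and solutions with $\theta$ near $0$ or $\frac\pi2$ were built from the Toda system in \cite{dKPW}. Kowalczyk, Liu and Pacard proved in \cite{KLP1} that $\M$ is a smooth curve and that $\theta$ is onto on each component. In \cite{KLP2} they proved that $\theta(u)$ determines $u$ when it is close enough to $0$ or $\frac\pi2$, and deduced that $\M$ is connected. Their conjecture \cite[Section 2]{KLP1} that $\theta$ is a diffeomorphism was left open. Our main result settles it for the standard potential.

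\begin{theorem}\label{main}
Let $F$ be given by \eqref{quartic}. Then $\theta\colon\M\to(0,\frac\pi2)$ is a diffeomorphism. In particular, if $u_1,u_2\in\M$ and $\theta(u_1)=\theta(u_2)$, then $u_1\equiv u_2$.
\end{theorem}

It rests on a property of the linearized operator $L=-\Delta+F''(u)$.

\begin{theorem}\label{nondeg}
Let $F$ be given by \eqref{quartic} and let $u\in\M$. Every bounded solution of $L\phi=0$ in $\R^2$ is a linear combination of $u_x$ and $u_y$.
\end{theorem}

For the saddle solution this is due to Kowalczyk and Liu \cite{KL}. For arbitrary $u\in\M$, the nondegeneracy theorem of \cite{KLP1} excludes Jacobi fields which decay at infinity. It does not exclude bounded fields which move the ends parallel to themselves, and these are the ones that would appear at a critical point of $\theta$.

For general $F$ we do not prove that $\theta$ is injective. We do obtain a sharper form of the classification theorem of \cite{KLP2}, with a short proof which does not involve the Toda system.

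\begin{theorem}\label{center}
For every double well potential $F$ as above, $u\mapsto u(0)$ is a homeomorphism from $\M$ onto $(-1,1)$. Moreover $u(0)\to1$ as $\theta(u)\to0$, and $u(0)\to-1$ as $\theta(u)\to\frac\pi2$.
\end{theorem}

For \eqref{quartic} it follows that $u(0)$ is a strictly decreasing function of the angle.

Let us compare these results with the work that followed \cite{KLP2}. Gui, Liu and Wei \cite{GLW} gave a variational construction of four end solutions. Wang and Wei \cite{WW} proved that solutions of Morse index one have four ends, so Theorem \ref{main} applies to them. Liu and Wei \cite{LW} classified all solutions of finite Morse index of the elliptic sine-Gordon equation, and proved their nondegeneracy. That equation is integrable and its solutions are explicit. To our knowledge it was the only case in which uniqueness was known for all angles.

Four end solutions are the counterparts of the singly periodic Scherk minimal surfaces. These can be recovered from their conjugate surfaces, which are graphs over a rhombus \cite{Ka}. Our proof uses a similar change of viewpoint. The stress-energy tensor of $u$ has a potential, which is convex by Modica's inequality; this observation appears in the work of Smyrnelis \cite{Sm} and Wang \cite{Wa}. The gradient of the potential maps $\R^2$ onto a rhombus determined by $\theta$ (Section \ref{prelim}). We show in Section \ref{graph} that, as a function on this rhombus, $\int_0^u\sqrt{2F}$ defines a spacelike graph of prescribed mean curvature in Minkowski space. The operator $L$ does not satisfy the maximum principle, but the linearization of the new equation does. To prove this we build supersolutions from conformal vector fields of Minkowski space (Sections \ref{graph} and \ref{proofprop}). Theorems \ref{main} and \ref{nondeg} are deduced in Section \ref{uniq}. Theorem \ref{center} is proved beforehand, in Section \ref{nodal}.

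\section{Preliminaries}\label{prelim}

In this section and the next one $F$ is general.

\subsection{Asymptotics and the moduli space}

Let $Q_1$ be the closed first quadrant. For $u\in\M$ we write
\[
\xx=(x,y),\qquad a=\sin\theta,\qquad b=\cos\theta,\qquad t=ax-by .
\]
We use the following facts from \cite{dKP,KLP1}.

\begin{itemize}
\item[(A)] We have $|u|<1$. There is $r\in\R$ such that $u-H(t+r)$ and its derivatives tend to $0$ at infinity in $Q_1$. Moreover $1-u^2+|\nabla u|+|D^2u|\le Ce^{-c|t|}$ in $Q_1$. By the definition of the topology and elliptic estimates, this holds uniformly along convergent sequences in $\M$.
\item[(B)] $\M$ is a smooth one dimensional manifold, and $\theta$ maps each of its components onto $(0,\frac\pi2)$. A nonzero tangent vector is a nonzero solution $\phi$ of $L\phi=0$, even in $x$ and $y$, such that $\phi-\big(\dot\theta\,(bx+ay)+\dot r\big)H'(t+r)\to0$ at infinity in $Q_1$. Here $\dot\theta,\dot r$ are the corresponding derivatives of $\theta,r$.
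\end{itemize}
The involution $u^*(x,y)=-u(y,x)$ preserves $\M$ and exchanges $a$ with $b$.

\begin{lemma}\label{limit}
Let $f\in C^1(Q_1)$ satisfy $|\nabla f|\le Ce^{-c|t|}$, and let $\nabla f\to0$ at infinity. Then $f$ has a limit at infinity in $Q_1$.
\end{lemma}

\begin{proof}
The function converges along the $x$ axis. By dominated convergence, its oscillation on the segment $Q_1\cap\{bx+ay=k\}$ tends to $0$ as $k\to\infty$.
\end{proof}

\subsection{The balancing formula and the associated rhombus}

We set
\[
W=\sqrt{2F(u)},\qquad p=\frac{\nabla u}{W},\qquad \rho=1-|p|^2,\qquad P=F(u)-\tfrac12|\nabla u|^2=\tfrac12W^2\rho ,
\]
\[
\sigma=\int_{-1}^1\sqrt{2F},\qquad w=\int_0^u\sqrt{2F},\qquad s=\frac\sigma2-w,\qquad \delta=s|_{\xx=0}.
\]
Since $u$ is not one dimensional, Modica's inequality is strict \cite{Mo,CGS}. Thus $P>0$ and $|p|<1$. From \eqref{AC} we get
\begin{equation}\label{gradP}
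\nabla P=(u_xu_{yy}-u_yu_{xy},\ u_yu_{xx}-u_xu_{xy}).
\end{equation}
This identity, which is the balancing formula for translations, says that there is a map $X=(X_1,X_2)\colon\R^2\to\R^2$ with
\begin{equation}\label{dX}
dX=P\,d\xx+\nabla u\,du,\qquad X(0)=0 .
\end{equation}
It commutes with the reflections in the axes, and $X_1$, $X_2$ have the signs of $x$, $y$.

\begin{lemma}\label{rhombus}
The map $X$ is a diffeomorphism onto $R=\{|X_1|/a+|X_2|/b<\sigma\}$, and
\begin{equation}\label{Xinf}
X-\big(a(\sigma-s),\,bs\big)\to0\quad\text{at infinity in }Q_1,
\end{equation}
uniformly along convergent sequences in $\M$. The function $\omega=w\circ X^{-1}$ has gradient
\begin{equation}\label{Domega}
D\omega=(\omega_1,\omega_2)=\frac{2p}{1+|p|^2}.
\end{equation}
Furthermore,
\begin{gather}
|X|\ge|s-\delta|,\qquad |X_2|\ge s-\delta\qquad\text{in }\R^2,\label{caus1}\\
s^2\le X_2^2+\sigma^2a^2\qquad\text{on the $y$ axis}.\label{caus2}
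\end{gather}
\end{lemma}

\begin{proof}
The gradients of the two components in \eqref{Xinf} are $(P,0)+(u_x-aW)\nabla u$ and $(0,P)+(u_y+bW)\nabla u$. By (A) and Lemma \ref{limit} both components have limits, with the stated uniformity. Following the $y$ axis and the $x$ axis respectively, we see that the limits are zero.

The matrix $DX$ is symmetric and positive definite, so $X$ is a diffeomorphism onto its image. By \eqref{Xinf} the image is a bounded open set whose boundary lies in $\partial R$. Hence it equals $R$. Formula \eqref{Domega} follows from $\nabla w=W\nabla u$ and $DX\,\nabla u=\frac12W^2(1+|p|^2)\nabla u$.

In particular $\omega$ is $1$-Lipschitz in the convex set $R$, which gives the first inequality in \eqref{caus1}. The second follows from $\omega(X_1,X_2)\ge\omega(0,X_2)\ge\omega(0)-|X_2|$. For \eqref{caus2} we compare $\omega(0,X_2)$ with the limit $\sigma/2$ of $\omega$ at the vertex $(\sigma a,0)$.
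\end{proof}

From now on we identify functions on $\R^2$ and on $R$ by means of $X$.

\section{The nodal set of the difference of two solutions}\label{nodal}

It is shown in \cite{KL,KLP1} that a nodal domain of a decaying Jacobi field cannot lie on one side of an axis. We need a nonlinear version of this fact, which we obtain by the sliding method \cite{BN}.

\begin{lemma}\label{slide}
Let $u_1,u_2\in\M$ and let $\Omega$ be a component of $\{u_1>u_2\}$. If $\Omega$ is unbounded, assume that $u_1-u_2\to0$ at infinity in $\Omega$. Then $\Omega$ meets both axes.
\end{lemma}

\begin{proof}
Suppose not. Replacing $(u_1,u_2)$ by $(u_2^*,u_1^*)$ and reflecting if necessary, we may assume that $\Omega\subset\{x>0\}$. In $\overline\Omega$ the function $u^\tau=u_2(x+\tau,y)$ is strictly increasing in $\tau\ge0$. Fix $\mu>0$ such that $F''>0$ in $[1-\mu,1]$, and let
\[
K=\{\xx\in\overline\Omega\ :\ u_1\ge-1+\mu,\ u_2\le1-\mu\}.
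\]
If $\sup_\Omega(u_1-u^\tau)$ is positive, it is attained at a point of $\Omega$. There $F'(u_1)\le F'(u^\tau)$, which forces the point to belong to $K$. Hence $u^\tau\ge u_1$ in $K$ implies $u^\tau\geq u_1$ in $\Omega$.

By the hypothesis and (A), the set $K$ stays within a bounded distance of the ends of $u_2$, and $\sup_Ku_1<1$. Therefore $u^\tau\ge u_1$ in $K$ for large $\tau$. Also, for each $\tau>0$, the difference $u^\tau-u_1$ has a positive lower bound on $K$ outside a large ball.

Let $\tau_0$ be the least $\tau\ge 0$ with $u^\tau\ge u_1$ in $\Omega$. Clearly $\tau_0>0$. Then $u^{\tau_0}>u_1$ on $\partial\Omega$, and in $\Omega$ by the strong maximum principle. So $\inf_K(u^{\tau_0}-u_1)>0$, and $\tau_0$ can be decreased. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{center}]
Suppose that $u_1\not\equiv u_2$ and $u_1(0)=u_2(0)$. We label the solutions so that either $\theta_1<\theta_2$, or $\theta_1=\theta_2$ and $r_1\le r_2$. Then $\limsup_{|\xx|\to\infty}(u_1-u_2)\le0$ by (A).

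The difference $u_1-u_2$ solves a linear equation $\Delta v=c(\xx)v$. By unique continuation, its leading term at the origin is a nonconstant homogeneous harmonic polynomial. Hence the origin lies on the boundary of a component $\Omega_+$ of $\{u_1>u_2\}$, and of a component $\Omega_-$ of $\{u_1<u_2\}$.

By Lemma \ref{slide}, $\Omega_+$ meets both axes, so it is invariant under both reflections. Take a path in $\Omega_+$ joining the axes, fold it into $Q_1$ and reflect it. This gives a loop in $\Omega_+$ which winds once around the origin. The connected set $\Omega_-$ avoids this loop and accumulates at $0$, so the loop winds around each of its points. Thus $\Omega_-$ is bounded and $\sup_{\Omega_-}|\xx|<\sup_{\Omega_+}|\xx|$. Now Lemma \ref{slide} applies to $\Omega_-$, and the same argument yields the opposite inequality. We conclude that $u\mapsto u(0)$ is injective.

At the origin, \eqref{caus2} reads $\delta\le\sigma a$. So $u(0)\to1$ as $\theta\to0$ and, using $u^*$, $u(0)\to-1$ as $\theta\to\frac\pi2$. By (B), the continuous map $u\mapsto u(0)$ is onto $(-1,1)$. A continuous bijection between one dimensional manifolds is a homeomorphism.
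\end{proof}

\section{The spacelike graph of a solution}\label{graph}

In the rest of the paper $F$ is given by \eqref{quartic}. With $z=1-u$ we have
\[
W=1-u^2,\qquad \sigma=\tfrac43,\qquad w=u-\tfrac13u^3,\qquad s=\tfrac13z^2(3-z).
\]
We also write
\[
q=-p_2,\qquad \eta=\tfrac43\sin^2\theta .
\]
Note that $0\le q<1$ for $y\ge0$.

\subsection{The equation and its linearization}

Consider the graph of $\omega$ in $\R^3$ with the Minkowski metric $|dX|^2-dw^2$. By \eqref{Domega} it is spacelike, and
\[
\gamma:=(1-|D\omega|^2)^{-1/2}=\frac{1+|p|^2}{\rho},\qquad 1+\gamma=\frac2\rho,\qquad \gamma D\omega=\frac{2p}\rho .
\]
Its unit normal is $N=\gamma(D\omega,1)$ and its mean curvature is $\mathcal H=\operatorname{div}(\gamma D\omega)$. The induced metric $g$ satisfies $\Delta_g\omega=\gamma\mathcal H$. On the other hand, \eqref{dX} and \eqref{AC} give
\[
g=P^2|d\xx|^2+(2P+|\nabla u|^2-W^2)\,du^2=P^2|d\xx|^2,\qquad \Delta w=-2uW^2(1+|p|^2).
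\]
Hence $\gamma\mathcal H=P^{-2}\Delta w$, that is,
\begin{equation}\label{dual}
\mathcal E(\omega):=\operatorname{div}(\gamma D\omega)-h(\omega)(1+\gamma)=0,
\end{equation}
where $h$ is the function of $w$ defined by
\[
h=-\frac{4u}{W^2},\qquad\text{so that}\qquad h'=\frac{dh}{dw}=-\frac{4(1+3u^2)}{W^4}.
\]
We define
\[
\T\psi=-\frac{W^4\rho}{8}\,\frac{d}{d\ve}\Big|_{\ve=0}\mathcal E(\omega+\ve\psi).
\]
This operator has smooth coefficients, and its principal part is $-a^{ij}\partial_{ij}$ with $(a^{ij})$ positive definite. We will apply it to the functions
\[
\psi_D=s+X\cdot D\omega,\qquad \psi_B=-X_2-s\,\omega_2,\qquad \psi_K=\tfrac49-w^2-|X|^2+2w\,X\cdot D\omega .
\]
They are generated by a dilation, a boost and a special conformal transformation.

\begin{lemma}\label{fields}
We have $\T\omega_1=\T\omega_2=0$, $\T1=-(1+3u^2)$, and
\begin{align*}
\T\psi_D&=uW^2-(1+3u^2)s=-\tfrac23z^3,\\
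\T\psi_B&=(1+3u^2)X_2-uW^2q,\\
\T\psi_K&=\tfrac1{18}W^3(1-3u^2)+(1+u^2)|X|^2+\tfrac12\big|W^2p+2uX\big|^2 .
\end{align*}
\end{lemma}

\begin{proof}
Let $\xi\cdot\partial_X+\xi^0\partial_w$ be a conformal vector field with factor $\lambda=\lambda(w)$. This means that
\begin{equation}\label{killing}
D_X\xi+(D_X\xi)^T=2\lambda I,\qquad\partial_w\xi^0=\lambda,\qquad\partial_w\xi=D_X\xi^0 .
\end{equation}
Locally its flow moves the graph of $\omega$ through graphs, with vertical velocity $\psi=\xi^0-\xi\cdot D\omega$. Since $\mathcal E(\omega)=0$, we may compute the variation of $\mathcal E$ by following a point along the flow. The transformation law of the mean curvature under a conformal change of metric gives
\[
\dot{\mathcal H}=-\lambda\mathcal H+2N(\lambda)=-\lambda h(1+\gamma)+2\gamma\lambda'.
\]
The height varies by $\xi^0$, and the gradient varies by $D\psi+D^2\omega\,\xi$. By \eqref{killing}, the scalar product of the last vector with $D\omega$ is $\gamma^{-2}D_X\xi^0\cdot D\omega$. Hence $\dot\gamma=\gamma\,D_X\xi^0\cdot D\omega$. Inserting this in $\dot{\mathcal H}-h'\xi^0(1+\gamma)-h\dot\gamma$, we obtain
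\begin{equation}\label{Tpsi}
\T\psi=-(1+3u^2)\xi^0-uW^2\big(\lambda+p\cdot D_X\xi^0\big)-\tfrac14W^4(1+|p|^2)\lambda' .
\end{equation}
Constant fields give the first assertions. For $\psi_D$, $\psi_B$, $\psi_K$ we take $(\xi,\xi^0,\lambda)$ equal to
\[
(-X,\ s,\ -1),\qquad\big((0,s),\ -X_2,\ 0\big),\qquad\big(-2wX,\ \tfrac49-w^2-|X|^2,\ -2w\big).
\]
In the last case we use $\frac49-w^2=\frac19W^2(4-u^2)$. The terms of \eqref{Tpsi} which contain neither $X$ nor $p$ add up to
\[
W^2\Big(-\tfrac19(1+3u^2)(4-u^2)+2uw+\tfrac12W^2\Big)=\tfrac1{18}W^3(1-3u^2).
\]
The other terms are $(1+3u^2)|X|^2+2uW^2p\cdot X+\frac12W^4|p|^2$.
\end{proof}

\subsection{Barriers}

\begin{definition}
A continuous function $\Psi$ on $\R^2$ is a \emph{barrier} for $u$ if
\begin{itemize}
\item[(i)] $\liminf_{|\xx|\to\infty}\Psi>0$;
\item[(ii)] near each point $\xx_0$ there is a smooth $\widetilde\Psi\ge\Psi$ with $\widetilde\Psi(\xx_0)=\Psi(\xx_0)$ and $\T\widetilde\Psi(\xx_0)>0$.
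\end{itemize}
\end{definition}

Positivity is not part of the definition; it will be proved in Section \ref{uniq}. By (ii) and ellipticity,
\begin{equation}\label{touch}
\text{if $\T\chi=0$, then $\Psi-\chi$ has no local minimum with value $0$.}
\end{equation}
Thanks to the involution $u\mapsto u^*$, it is enough to treat solutions with $u(0)\ge0$, that is, with $\delta\le\frac23$.

\begin{proposition}\label{barrier}
There is a constant $\ve_0>0$ such that, for each $u\in\M$ with $u(0)\ge0$, the following function on $\{y\ge0\}$, extended evenly in $y$, is a barrier:
\begin{align}
\Psi&=\psi_K+\ve_0&&\text{if }\ \tfrac5{24}\le\delta\le\tfrac23,\label{B1}\\
\Psi&=\psi_K+\tfrac16\big(\psi_D-\tfrac15\delta-\tfrac1{300}\big)&&\text{if }\ \tfrac1{160}\le\delta\le\tfrac5{24},\label{B2}\\
\Psi&=\psi_D+\tfrac54\psi_B+\tfrac{13}{20}\delta\,\omega_2-\tfrac1{10}\delta&&\text{if }\ 0<\delta\le\tfrac1{160}.\label{B3}
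\end{align}
\end{proposition}

\section{Proof of Proposition \ref{barrier}}\label{proofprop}

\subsection{The behavior at infinity}

\begin{lemma}\label{infinity}
At infinity in $Q_1$ we have
\[
\liminf\psi_K\ge0,\qquad\liminf\big(\psi_K+\tfrac16\psi_D\big)\ge\tfrac16\eta,\qquad\liminf\big(\psi_D+\tfrac54\psi_B\big)\ge\eta .
\]
On $\{u=0\}$ the three functions converge to these values, uniformly along convergent sequences in $\M$.
\end{lemma}

\begin{proof}
Substituting $X=(a(\sigma-s),bs)$ and $D\omega=(a,-b)$ gives $\psi_K=\psi_B=0$ and $\psi_D=\eta$, for every $s\in[0,\sigma]$. Consider a sequence of points tending to infinity along which $u$ converges. If the limit lies in $(-1,1)$, then $D\omega\to(a,-b)$ by (A), and we conclude by \eqref{Xinf}. This also proves the last assertion.

Each of the three functions has the form $A_0+A_1\omega_1-A_2\omega_2$, where the $A_i$ are polynomials in $(X,w)$. If $u\to1$, then $A_2\to0$ and $\lim A_1\ge0$. If $u\to-1$, then $A_1\to0$ and $\lim A_2\ge0$. So it suffices to show that $\liminf\omega_1\ge a$ in the first case and $\liminf(-\omega_2)\ge b$ in the second. The second statement is the first one for $u^*$.

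Fix $k\in(2a,2)$, $a'\in(0,a)$, and $\bar u\in(0,1)$ with $F''\ge k^2$ in $[\bar u,1]$. Let $\Omega=\{x>x_0,\ u>\bar u\}$. A direct computation gives $LW=-4P<0$. Hence
\[
f=u_x-a'W+e^{-k(x-x_0)}
\]
satisfies $Lf\ge0$ in $\Omega$. If $x_0$ is large, (A) shows that $f\ge0$ on $\partial\Omega$ and that $\liminf f\ge0$ at infinity. Since $F''(u)>0$ in $\Omega$, we get $f\ge0$ there.

Next, $|\nabla\log W|\le2$, and the points of $\Omega$ lie within distance $ax+C$ of $\{u=0\}$. So $W\ge ce^{-2ax}$ in $\Omega$. It follows that
\[
\omega_1\ge p_1\ge a'-Ce^{-(k-2a)x}\quad\text{in }\Omega.
\]
We let $x\to\infty$ and then $a'\to a$.
\end{proof}

To use this lemma we need a lower bound for the angle in terms of $u(0)$.

\begin{lemma}\label{angle}
If $\delta\le\frac1{160}$, then $\eta>\frac34\delta$. If $\frac1{160}\le\delta\le\frac5{24}$, then $\eta>\frac15\delta+\frac1{300}$.
\end{lemma}

\begin{proof}
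Let $u_0=u(0)$, $m=u_0^2$ and $W_0=1-m$. The condition $\delta\le\frac5{24}$ means $u_0\ge\frac12$. We work on the positive $y$ axis, parametrized by $u$. There \eqref{caus2} reads
\begin{equation}\label{eta}
\eta\ge\tfrac34(s^2-X_2^2).
\end{equation}
On this half axis $P_y=u_{xx}u_y\le0$. Therefore $V\le|u_y|\le W$ for $|u|<u_0$, where $V=(W^2-W_0^2)^{1/2}$. We have $\partial_yX_2=\frac12(W^2+u_y^2)$, and $v\mapsto(W^2+v^2)/(2v)$ decreases in $(0,W]$. Thus
\begin{equation}\label{dX2}
-\frac{dX_2}{du}\le V+\frac{W_0^2}{2V}=W+\frac{W_0^4}{2V(W+V)^2}.
\end{equation}

\noindent{\bf Step 1.} At the level $u=0$ we get $X_2\le J(m):=\int_0^{u_0}V\,du+\frac12W_0^2I(m)$, where
\[
I(m)=\int_0^{u_0}\frac{du}V=\int_0^{\pi/2}\frac{d\varphi}{(2-m-m\sin^2\varphi)^{1/2}} .
\]
Here $J'=\frac12W_0^2I'$, and $J\to\frac23$ as $m\to1$. Using $1+\sin^2\varphi\ge2\sin\varphi$ we find
\[
I'(m)\ge\int_0^{\pi/2}\frac{\sin\varphi\,d\varphi}{(2W_0+m\cos^2\varphi)^{3/2}}=\frac1{2W_0\sqrt{1+W_0}} .
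\]
So $J'\ge\frac14W_0-\frac18W_0^2$. Integration from $m$ to $1$ yields
\[
s-X_2\ge\ell:=\tfrac18W_0^2-\tfrac1{24}W_0^3\qquad\text{at the level }u=0 .
\]
Since $\ell<0.053$, \eqref{eta} gives $\eta\ge\ell-\frac34\ell^2\ge0.96\,\ell$. We have $d\ell/d\delta=\frac14u_0(1+u_0^2)$, so $\ell$ is a concave function of $\delta$. The quantity $0.96\,\ell-\frac15\delta$ exceeds $0.008$ at $u_0=0.5$ and exceeds $0.004$ at $u_0=0.85$. This proves the lemma for $0.5\le u_0\le0.85$.

\smallskip
\noindent{\bf Step 2.} Let $u_0\ge0.85$. For $-\frac23\le u\le0$ we have $W\ge\frac59\ge2W_0$. Hence $2V(W+V)^2\ge8WV^2\ge6W^3$. Also
\[
\int_0^{2/3}\frac{du}{(1-u^2)^3}=0.99+\tfrac3{16}\log5<1.3 .
\]
By \eqref{dX2}, at the level $u=-\frac23$, where $s=\frac{100}{81}$, we obtain
\[
s-X_2\ge\ell_1:=\tfrac18W_0^2\big(1-\tfrac13W_0-\tfrac74W_0^2\big).
\]
As $\ell_1<0.01$, \eqref{eta} gives $\eta\ge1.844\,\ell_1$. The ratio
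\[
\frac{\ell_1}\delta=\frac{3(1+u_0)^2}{8(2+u_0)}\Big(1-\tfrac13W_0-\tfrac74W_0^2\Big)
\]
increases with $u_0$. It exceeds $0.347$ at $u_0=0.85$ and $0.407$ at $u_0=0.9$.

For $0.85\le u_0\le0.9$ we thus have $\eta>0.63\,\delta$ and $\delta>0.009$, so $\eta-\frac15\delta>\frac1{300}$. For $u_0\ge0.9$, a range which includes all $\delta\le\frac1{160}$, we have $\eta>\frac34\delta$. If in addition $\delta\ge\frac1{160}$, then $\eta-\frac15\delta>\frac{0.55}{160}>\frac1{300}$.
\end{proof}

Since $|\omega_2|<1$, Lemmas \ref{infinity} and \ref{angle} show that the functions \eqref{B1}--\eqref{B3} satisfy condition (i).

\subsection{A gradient estimate}

The next lemma is needed only for \eqref{B3}.

\begin{lemma}\label{gradient}
Let $\delta\le\frac1{160}$ and $\kappa=1-\frac32\delta$. Then
\[
X_2\ge(\kappa s-9\delta^3)\,q\qquad\text{in }\{u\ge0,\ y\ge0\}.
\]
\end{lemma}

\begin{proof}
By Hopf's lemma $u_{yy}<0$ on the $x$ axis. So $X_2/q$ extends to a positive continuous function on $\R^2$. Let $\Theta=\kappa s-X_2/q$. On $\{u=0\}$ we have $\Theta\le\frac23\kappa-(\frac23-\delta)=0$, by \eqref{caus1}. At infinity in $\{u\ge0\}$ we have $\limsup\Theta\le0$, because along subsequences either $s\to0$ or $X_2/q-s\to0$. If the lemma fails, $\Theta$ therefore attains its maximum $c>9\delta^3$ over $\{u\ge0\}$ at a point $\xx_0=(x_0,y_0)$ with $u>0$ and $y_0\ge0$.

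Near $\xx_0$ we have $\kappa s-c>0$, and we define
\[
f=\frac W{\kappa s-c},\qquad G=Wf,\qquad\Xi=fX_2+u_y=fq\,(c-\Theta).
\]
Thus $\Xi\ge0$ for $y\ge0$, and $\Xi$ vanishes at $\xx_0$ together with $\Xi_y$. We regard $f$ and $G$ as functions of $u$. From \eqref{dX},
\[
\Delta X_2=2F'u_y,\qquad\nabla u\cdot\nabla X_2=\tfrac12W^2(1+|p|^2)u_y.
\]
Let $A=2F'f+W^2(1+|p|^2)f'$. Then $L\Xi=X_2\,L(f(u))-Au_y$. Substituting $u_y=\Xi-fX_2$ we get
\[
(L+A)\Xi=X_2\big(\rho\Lambda_0+|p|^2\Lambda_1\big),
\]
\[
\Lambda_0=F''f-F'f'+2F'f^2+W^2ff',\qquad\Lambda_1=\big(F'f-W^2f'+W^2f^2\big)' .
\]
Since $W^2f'=F'f+\kappa G^2$ and $G'=f(\kappa G-4u)$, these expressions reduce to
\[
\Lambda_0=fG\Big(\kappa G-4u-\frac{2W}G-3\delta u\Big),\qquad\Lambda_1=3\delta fG\,(\kappa G-4u).
\]
Put $G_0=W^2/s=3(1+u)^2/(2+u)$. For $0<u<1$ we have $G_0\ge4u$, $s\le z^2$, and
\[
G_0-4u-\frac{2W}{G_0}=\frac{z\,(1+4u+u^2)}{3(1+u)(2+u)}\ge\frac{uz}3 .
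\]
Moreover $G\ge\kappa G\ge G_0(1+c/s)\ge G_0+4uc/z^2$. It follows that $\Lambda_1>0$ and, by the inequality of arithmetic and geometric means,
\[
\frac{\Lambda_0}{fG}\ge u\Big(\frac z3+\frac{4c}{z^2}-3\delta\Big)\ge3u\big((c/9)^{1/3}-\delta\big)>0 .
\]
So $(L+A)\Xi>0$ near $\xx_0$ in $\{y>0\}$, and the nonnegative function $\Xi$ cannot vanish there. This excludes $y_0>0$. The case $y_0=0$ is excluded by Hopf's lemma.
\end{proof}

\subsection{The differential inequality}

It remains to check condition (ii). The functions \eqref{B1} and \eqref{B2} are smooth in $\R^2$. By Lemma \ref{fields} and \eqref{caus1},
\begin{equation}\label{TK}
\T\psi_K\ge(1+u^2)(s-\delta)^2-E,\qquad E:=\tfrac1{18}W^3(3u^2-1)=\tfrac1{18}W^3(2-3W)\le\tfrac1{288}.
\end{equation}

\noindent{\bf The function \eqref{B1}.} Here $0\le u(0)\le\frac12$. If $u^2<\frac13$, then $E<0$. If $u^2\ge\frac13$, then $|s-\delta|\ge\frac8{9\sqrt3}-\frac{11}{24}>0.054$, and $\frac43(0.054)^2>\frac1{288}$. So the lower bound in \eqref{TK} is positive on the compact set $(u,\delta)\in[-1,1]\times[\frac5{24},\frac23]$. We choose $4\ve_0$ smaller than its minimum. Then $\T\Psi>0$.

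\medskip
\noindent{\bf The function \eqref{B2}.} Now
\[
\T\Psi\ge(1+u^2)(s-\delta)^2+\tfrac16(1+3u^2)\big(\tfrac15\delta+\tfrac1{300}\big)-E-\tfrac19z^3 .
\]
Suppose first that $u\le\frac15$, so that $z\in[\frac45,2]$. The function
\[
z^{-3/2}\big(s-\tfrac5{24}\big)=z^{1/2}-\tfrac13z^{3/2}-\tfrac5{24}z^{-3/2}
\]
is concave, and exceeds $0.36$ at both endpoints. Hence $(s-\delta)^2>\frac18z^3>\frac19z^3+\frac1{288}$, and $\T\Psi>0$.

For $u\ge\frac15$ we use the identity
\begin{gather*}
\tfrac1{30}(1+3u^2)s-E-\tfrac19z^3=\tfrac1{90}z^2\,\Pi(u),\\
\Pi(u)=15u^6+30u^5-5u^4-37u^3-9u^2+21u-3 .
\end{gather*}
By Descartes' rule, $\Pi''$ has exactly one positive zero $u_c$, and evaluation shows that $0.5<u_c<0.7$. We have $\Pi(0.72)>0.19$ and $0<\Pi'(0.72)<0.76$. So the tangent line at $0.72$ is positive on $[0.5,1]$, and $\Pi>0$ in $[u_c,1]$ by convexity. Since $\Pi(\frac15)>0.5$, concavity gives $\Pi>0$ in $[\frac15,u_c]$ as well. Using $1+u^2\ge\frac12(1+3u^2)$, we conclude that
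\[
\T\Psi>\frac{1+3u^2}6\Big(3(s-\delta)^2-\frac{s-\delta}5+\frac1{300}\Big)=\frac{1+3u^2}2\Big(s-\delta-\frac1{30}\Big)^2\ge0 .
\]

\noindent{\bf The function \eqref{B3}.} Let $\widetilde\Psi$ be given by the formula \eqref{B3} in the whole plane. Thus
\[
\widetilde\Psi=\psi_D+\tfrac54B-\tfrac1{10}\delta,\qquad B=-X_2-\big(s-\tfrac{13}{25}\delta\big)\omega_2 ,
\]
and $B$ is odd in $y$. On the $x$ axis $s\le\delta$, and hence $2(s-\frac{13}{25}\delta)<\kappa s-9\delta^3$. For $y\ge0$ we have $0\le-\omega_2\le2q$. So Lemma \ref{gradient} gives $B\le0$ for $y\ge0$ near the axis. Consequently $\widetilde\Psi\ge\Psi$ in a neighborhood of the axis. By symmetry it now suffices to prove that
\[
\T\widetilde\Psi=-\tfrac23z^3+\tfrac54\big((1+3u^2)X_2-uW^2q\big)+\tfrac1{10}\delta(1+3u^2)
\]
is positive for $y\ge0$.

Let $u=-v\le0$. We discard the nonnegative terms $-\frac54uW^2q$ and $\frac1{10}\delta(1+3u^2)$, and use $X_2\ge s-\delta$. Since $s-5\delta\ge0.63+v-\frac13v^3$ and $W^2\le1-v^2$,
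\begin{align*}
4\,\T\widetilde\Psi&\ge(1+3v^2)(s-5\delta)-4vW^2\\
&\ge0.63-3v+1.8v^2+5.4v^3=0.03+5.4\big(v-\tfrac13\big)^2(v+1)>0 .
\end{align*}

Let $u\ge0$. Lemma \ref{gradient} gives $sq\le X_2+\frac32\delta s+9\delta^3$. We have $uW^2/s\le4$ and
\[
1+3u^2-\frac{uW^2}s=\frac{2z^3}{3s}=\frac{2z}{3-z}.
\]
Together with $X_2\ge s-\delta$, this yields
\[
(1+3u^2)X_2-uW^2q\ge\tfrac23z^3-\frac{2z\delta}{3-z}-\tfrac32\delta uW^2-36\delta^3 .
\]
Therefore
\[
\frac{\T\widetilde\Psi}\delta\ge\frac{z^3}{6\delta}-\frac{5z}{2(3-z)}-\frac{15}8uW^2-45\delta^2+\frac{4-6z+3z^2}{10}.
\]
For $0\le z\le1$ we have $\frac3{3-z}\le1+\frac z2$ and $uW^2\le4z^2(1-z)$. As $\delta\le\frac1{160}$, we arrive at
\[
\frac{\T\widetilde\Psi}\delta\ge0.39-\big(\tfrac32z-10z^3\big)-\big(8z^2-24z^3\big)\ge0.39-\frac1{\sqrt{20}}-\frac{32}{243}>0 .
\]
Proposition \ref{barrier} is proved.\qed

\section{Uniqueness of solutions with a given angle}\label{uniq}

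\subsection{Positivity of the barriers}

\begin{lemma}\label{criterion}
Let $u\in\M$, $u(0)\ge0$. If some barrier for $u$ is positive on
\[
\Sigma=\{u=0\}\cup\{x=0,\ u\ge0\},
\]
then all barriers for $u$ are positive in $\R^2$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the given barrier. The complement of $\Sigma$ is the disjoint union of the four open sets $\{u>0,\ \pm x>0\}$ and $\{u<0,\ \pm y>0\}$. In each of them, one of the functions $\pm\omega_1$, $\pm\omega_2$ is a positive solution $\chi$ of $\T\chi=0$, and the subset where $\Psi\le0$ is compact. If this subset were nonempty, $\Psi/\chi$ would attain a minimum $\mu$, and $\Psi-\mu\chi$ would contradict \eqref{touch}. So $\Psi>0$ in $\R^2$.

Let $\Psi'$ be another barrier. For $\tau\in[0,1]$ the function $(1-\tau)\Psi+\tau\Psi'$ is a barrier, so its infimum is not $0$, by (i) and \eqref{touch}. These functions are bounded below by a positive constant outside a fixed ball. By continuity in $\tau$ they are all positive.
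\end{proof}

\begin{proposition}\label{positive}
If $u\in\M$ and $u(0)\ge0$, then all barriers for $u$ are positive.
\end{proposition}

\begin{proof}
By Theorem \ref{center}, the set $\M^+=\{u\in\M:u(0)\ge0\}$ is connected. Let $S$ be the subset on which the proposition holds.

If $u(0)=0$, then $\Sigma\cap Q_1$ is the graph of an increasing function, and $dX=P\,d\xx$ along it. So $|X|$ increases to its limit, which is $\frac23$ by \eqref{Xinf}. Thus $\psi_K=\frac49-|X|^2\ge0$ on $\Sigma$. Lemma \ref{criterion}, applied to \eqref{B1}, shows that $u\in S$.

Now let $u_n\to u$ in $\M^+$. After passing to a subsequence, the same case of Proposition \ref{barrier} applies to all $u_n$ and to $u$. The corresponding barriers satisfy $\Psi_n\to\Psi$ locally uniformly. If $u_n\in S$, then $\Psi\ge0$. Hence $\Psi>0$ by \eqref{touch}, and $u\in S$.

Conversely, let $u\in S$. By the last assertion of Lemma \ref{infinity} and by Lemma \ref{angle}, $\Psi_n>0$ on the part of $\{u_n=0\}$ outside a ball independent of $n$. By (A) we may assume that this ball contains $\{x=0,\ u_n\ge0\}$. In the ball $\Psi_n>0$ for large $n$. So $u_n\in S$ by Lemma \ref{criterion}.

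Thus $S$ is nonempty, closed and open, and $S=\M^+$.
\end{proof}

\subsection{Conclusion of the proof: bounded Jacobi fields}

We now pass from the kernel of $L$ to the kernel of $\T$. The passage is a variant of the classical Moutard transformation.

\begin{proof}[Proof of Theorem \ref{nondeg}]
We may assume that $u(0)\ge0$. Let $\phi$ be bounded with $L\phi=0$; then $\nabla\phi$ is bounded too. Since $Lu_x=Lu_y=0$, there is a map $\beta=(\beta_1,\beta_2)$ with
\begin{equation}\label{beta}
\begin{aligned}
\nabla\beta_1&=(\phi u_{yy}-u_y\phi_y,\ u_y\phi_x-\phi u_{xy}),\\
\nabla\beta_2&=(u_x\phi_y-\phi u_{xy},\ \phi u_{xx}-u_x\phi_x).
\end{aligned}
\end{equation}
Along an end, any limit of translates of $\phi$ is a bounded Jacobi field of a one dimensional heteroclinic solution. By the Liouville theorem of \cite{BCN}, such a field is a multiple of $H'$, and for it the right hand sides of \eqref{beta} vanish. Together with (A), this shows that Lemma \ref{limit} applies to $\beta$ in each quadrant. The four limits coincide, because adjacent quadrants share a half axis. Subtracting a constant, we may assume that $\beta\to0$ at infinity.

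By \eqref{beta}, the map $\dot X=\beta+\phi\nabla u$ satisfies
\[
d\dot X=\big(F'(u)\phi-\nabla u\cdot\nabla\phi\big)\,d\xx+\nabla\phi\,du+\nabla u\,d\phi .
\]
So the pair $(u+\ve\phi,\ X+\ve\dot X)$ satisfies \eqref{AC} and the differential relation in \eqref{dX} up to errors which are $O(\ve^2)$ in $C^\infty_{loc}$. Equation \eqref{dual} was derived locally from these two relations alone. Hence the graph $\omega_\ve$ which this pair defines locally satisfies $\mathcal E(\omega_\ve)=O(\ve^2)$. Its vertical velocity
\[
\psi=W\phi-D\omega\cdot\dot X=\frac{W\rho\,\phi-2p\cdot\beta}{1+|p|^2}
\]
therefore solves $\T\psi=0$. By (A), $W\rho\to0$ at infinity, so $\psi\to0$ there.

Let $\Psi$ be the barrier of Proposition \ref{barrier}. By Proposition \ref{positive}, $\inf\Psi>0$. If $\psi\not\equiv0$, then $|\psi|/\Psi$ attains a positive maximum. A multiple of $\psi$ then touches $\Psi$ from below, contrary to \eqref{touch}. Thus $\psi\equiv0$, which means that
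\[
P\phi=\beta\cdot\nabla u .
\]
By \eqref{gradP} and \eqref{beta}, $u_x\nabla\beta_1+u_y\nabla\beta_2=\phi\nabla P$. Differentiating the displayed identity we get $P\nabla\phi=D^2u\,\beta$. So $\zeta=\beta/P$ satisfies $\phi=\zeta\cdot\nabla u$ and $\nabla\phi=D^2u\,\zeta$. Inserting these expressions in \eqref{beta}, we find $\nabla\beta_i=\zeta_i\nabla P$. Hence $\zeta$ is constant, and $\phi=\zeta_1u_x+\zeta_2u_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $d\theta$ vanishes at $u\in\M$. By (B), there is a nonzero bounded solution of $L\phi=0$ which is even in $x$ and in $y$. This contradicts Theorem \ref{nondeg}, since $u_x$ is odd in $x$ and $u_y$ is odd in $y$. So $\theta$ has no critical points. By Theorem \ref{center}, $\M$ is an interval, and therefore $\theta$ is strictly monotone. It is onto by (B), so it is a diffeomorphism.
\end{proof}

\begin{thebibliography}{99}

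\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa 25 (1997), 69--94.

\bibitem{BN} H. Berestycki and L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{CGS} L. Caffarelli, N. Garofalo and F. Seg\`ala, \emph{A gradient bound for entire solutions of quasi-linear equations and its consequences}, Comm. Pure Appl. Math. 47 (1994), 1457--1473.

\bibitem{DFP} H. Dang, P. C. Fife and L. A. Peletier, \emph{Saddle solutions of the bistable diffusion equation}, Z. Angew. Math. Phys. 43 (1992), 984--998.

\bibitem{dKP} M. del Pino, M. Kowalczyk and F. Pacard, \emph{Moduli space theory for the Allen-Cahn equation in the plane}, Trans. Amer. Math. Soc. 365 (2013), 721--766.

\bibitem{dKPW} M. del Pino, M. Kowalczyk, F. Pacard and J. Wei, \emph{Multiple-end solutions to the Allen-Cahn equation in $\R^2$}, J. Funct. Anal. 258 (2010), 458--503.

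\bibitem{Gui} C. Gui, \emph{Symmetry of some entire solutions to the Allen-Cahn equation in two dimensions}, J. Differential Equations 252 (2012); arXiv:1102.4022.

\bibitem{GLW} C. Gui, Y. Liu and J. Wei, \emph{On variational characterization of four-end solutions of the Allen-Cahn equation in the plane}, J. Funct. Anal. 271 (2016).

\bibitem{Ka} H. Karcher, \emph{Embedded minimal surfaces derived from Scherk's examples}, Manuscripta Math. 62 (1988), 83--114.

\bibitem{KL} M. Kowalczyk and Y. Liu, \emph{Nondegeneracy of the saddle solution of the Allen-Cahn equation}, Proc. Amer. Math. Soc. 139 (2011), 4319--4329.

\bibitem{KLP1} M. Kowalczyk, Y. Liu and F. Pacard, \emph{The space of 4-ended solutions to the Allen-Cahn equation in the plane}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012), 761--781; arXiv:1106.1991.

\bibitem{KLP2} M. Kowalczyk, Y. Liu and F. Pacard, \emph{The classification of four-end solutions to the Allen-Cahn equation on the plane}, Anal. PDE 6 (2013), 1675--1718; arXiv:1109.5604.

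\bibitem{LW} Y. Liu and J. Wei, \emph{A complete classification of finite Morse index solutions to elliptic sine-Gordon equation in the plane}, arXiv:1806.06921.

\bibitem{Mo} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985), 679--684.

\bibitem{Sm} P. Smyrnelis, \emph{Gradient estimates for semilinear elliptic systems and other related results}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).

\bibitem{Wa} K. Wang, \emph{Some remarks on the structure of finite Morse index solutions to the Allen-Cahn equation in $\R^2$}, arXiv:1506.00499.

\bibitem{WW} K. Wang and J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019), 1044--1119.

\end{thebibliography}

\end{document}
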